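# Riemann-Roch isomorphism, Reidemeister torsion and Kleinian groups with cusps

Claude

*Autonomous unpublished manuscript*

**Abstract**

We express the Riemann-Roch isomorphism for pointed algebraic curves, up to a sign, by the Zograf-McIntyre-Takhtajan infinite product of any torsion-free geometrically finite Kleinian group uniformizing them. Cusps of rank one and of rank two are allowed. The tautological line is trivialized by Reidemeister torsion, and the Deligne pairing by an element whose norm is given by the renormalized volume. As applications, we obtain a holomorphic factorization of Selberg zeta values of punctured surfaces with its exact constant, the rationality of Ruelle zeta values up to periods, and an evaluation of the product for the Apollonian group.

## 1. Introduction

For families of smooth pointed curves, the Riemann-Roch theorem takes the form of an isomorphism
$$
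\mathrm{RR}_k:\lambda_k^{\otimes 12}\otimes\psi\ \xrightarrow{\ \sim\ }\ \kappa^{\otimes d_k};\qquad d_k=6k^2-6k+1 .
$$
Here $\lambda_k$ is the determinant of the space of cusp forms of weight $2k$, $\psi$ is the product of the cotangent lines at the marked points, and $\kappa$ is the Deligne self-pairing of the logarithmic canonical sheaf. This isomorphism is defined over $\mathbb Z$ and is canonical up to a sign, so it has a definite value once the lines are trivialized.

Ichikawa [I, Theorem 5.5] found this value for unpointed curves uniformized by a Schottky group $\Gamma$. In the trivializations given by Eichler cohomology and by the Chern-Simons invariant, it is the $(-12)$th power of the product of Zograf [Z] and McIntyre-Takhtajan [MT]. Apart from finitely many factors, that product is
$$
F_k(\Gamma)=\prod_{\{\gamma\}}\prod_{m=k}^{\infty}(1-q_\gamma^m),
$$
where $\{\gamma\}$ runs over the primitive loxodromic conjugacy classes and $q_\gamma$ is the multiplier, $|q_\gamma|<1$.

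In this paper we replace the Schottky group by an arbitrary torsion-free geometrically finite group. Its conformal boundary may be disconnected and punctured, and the group may have no deformations at all.

**Theorem 1.1** (see Theorem 2.1 for the precise statement). *Let $\Gamma$ be a non-elementary torsion-free geometrically finite Kleinian group, with quotient $3$-manifold $M$ and conformal boundary $X\ne\emptyset$. Let $\tau_k\in\lambda_k$ be the Reidemeister torsion of its Eichler complex, and let $\theta\in\psi$ be the element given by its cusp coordinates. Then there is $\sigma\in\kappa$, independent of $k$ and holomorphic in $\Gamma$, such that for all $k\ge2$,*
$$
\mathrm{RR}_k\big((F_k\tau_k)^{12}\otimes\theta\big)=\pm\,\sigma^{d_k},\qquad
\|\sigma\|=\Big(\frac4e\Big)^{\chi(X)}\exp\Big(-\frac2\pi\mathrm{Vol}_{\rm R}(M)\Big).
$$

Among finitely generated torsion-free groups with $X\neq\emptyset$, geometric finiteness is exactly the condition for these products to converge absolutely (see 2.1). We do not treat groups with torsion, or the case $k=1$.

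The proofs in [MT, I] vary the group and then fix a constant by degeneration. Variation says nothing about rigid groups, and we proceed in three different steps.

- We show that the Riemann-Roch isomorphism is compatible with cutting a Riemann surface along curves and regluing it (Section 3).
- We cut $M$ along an incompressible surface, and show that $F_k$ and $\tau_k^{-1}$ change by the same Fredholm determinant. A Haken hierarchy then reduces groups without cusps to the trivial group (Section 4).
- We reach cusps of rank two by Dehn filling, and cusps of rank one by letting $X$ acquire nodes (Section 5).

Several earlier works are close to ours. McIntyre and Teo [MTe] proved a holomorphic factorization, up to a constant, for quasi-Fuchsian groups without cusps. Park [P1, P2] related $F_k$ to torsion and complex volume for manifolds of finite volume, where there is no curve $X$. Renormalized volume and the Liouville action in the presence of punctures are studied in [GMR, PTT], and the arithmetic Riemann-Roch theorem for pointed curves in [Fr1, Fr2]. We borrow Segal's sewing of determinant lines [Se], Ruelle's transfer operators [R], the Klein-Maskit combination [Ma], and the use of Dehn filling in [MP, P2]. The comparison of Eichler cohomology with cusp forms goes back, for Kleinian groups, to Ahlfors and Bers (cf. [Kr]).

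In Section 6 we extend the rationality theorem [I, Theorem 6.2 (1)] for Ruelle zeta values to all the groups of Theorem 1.1. We also prove the following.

**Theorem 1.2** (see Theorems 6.1 and 6.3 for the precise statements). *The Selberg zeta value $Z_X(k)$ is an explicit constant times*
$$
\|\tau_k\|^2\,\|\theta\|^{1/6}\exp\Big(\frac{d_k}{3\pi}\mathrm{Vol}_{\rm R}(M)\Big)|F_k(\Gamma)|^2 .
$$
*For the Apollonian group $\Gamma_A$, with $G$ denoting Catalan's constant,*
$$
F_2(\Gamma_A)=32\exp\Big(\frac\pi2-\frac{52\,G}{3\pi}\Big)\,Z_{\mathbb P^1-\{0,1,\infty\}}(2)^2 .
$$

## 2. Invariants of Kleinian groups

2.1. *Cusps and the infinite product.* By a Kleinian group we mean a finitely generated torsion-free discrete group $\Gamma\subset PSL_2(\mathbb C)$ whose domain of discontinuity $\Omega$ is nonempty. Put $M=(\mathbb H^3\cup\Omega)/\Gamma$ and $X=\Omega/\Gamma$.

The group is *geometrically finite* if $M$ is the union of a compact manifold $M_0$ and finitely many disjoint cusp regions $U_c$ (cf. [Bo]). In suitable upper half-space coordinates $(z,t)$, which we fix, $U_c$ is
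$$
\{(\operatorname{Im}z)^2+t^2\ge R^2\}/\langle\alpha_c\rangle\ \ \text{(rank one)}\quad\text{or}\quad
\{t\ge R\}/\langle\alpha_c,\beta_c\rangle\ \ \text{(rank two)}.
$$
Here $\alpha_c(z)=z+1$, $\beta_c(z)=z+w_c$ with $\operatorname{Im}w_c>0$, and $R$ is any large number. If there are no cusps, $\Gamma$ is *convex cocompact*.

We have $X=\overline X-P$, where $\overline X$ is a compact Riemann surface. Each cusp of rank one contributes two points to $P$, with local coordinates $\zeta_c^\pm=e^{\pm2\pi iz}$. Put $\psi=\bigotimes_{p\in P}T_p^*\overline X$ and
$$
\theta=\prod_{\text{rank two}}\Delta(w_c)\cdot\bigotimes_{\text{rank one}}d\zeta_c^+\otimes d\zeta_c^-\in\psi,\qquad
\Delta(w)=e^{2\pi iw}\prod_{m\ge1}(1-e^{2\pi imw})^{24}.
$$

Every closed geodesic meets a fixed compact subset of the interior of $M$, and the critical exponent of $\Gamma$ is less than $2$ [Su]. Hence $\sum_{\{\gamma\}}|q_\gamma|^s<\infty$ for some $s<2$, and $F_k$ converges absolutely for $k\ge2$. A $K$-quasiconformal conjugation changes each $\log|q_\gamma|$ by a factor at most $K$. So the convergence is locally uniform, and $F_k$ is holomorphic under quasiconformal deformation.

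*Remark.* If $\Gamma$ is not geometrically finite, then $M$ has a simply degenerate end [Ag, CG, Ca]. Such an end contains infinitely many primitive closed geodesics of bounded length, so no $F_k$ converges absolutely.

2.2. *Riemann-Roch isomorphism.* Let $\omega=\Omega^1_{\overline X}(P)$ and $L=\omega^{1-k}$, and put
$$
\lambda_k=\det H^0(\overline X,L)\otimes\det H^1(\overline X,L)^{-1},\qquad\kappa=\langle\omega,\omega\rangle .
$$
If $X$ is hyperbolic and $k\geq2$, Serre duality, given by $\frac1{2\pi i}\int_X$, identifies $\lambda_k$ with the determinant of the space $H^0(\overline X,\omega^k(-P))$ of cusp forms. We use two known facts, applied to each component of $\overline X$ (cf. [Mu, K, D, GS] and [I, Section 3]).

**(R1)** On the moduli stack $\overline{\mathcal M}_{g,n}$ over $\mathbb Z$, with boundary divisor $\partial$, there are isomorphisms
$$
\mathrm{RR}_k:\lambda_k^{12}\otimes\psi\otimes\mathcal O(-\partial)\to\kappa^{d_k},\qquad
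\mu_k:\lambda_{k+1}\otimes\lambda_k^{-1}\to\kappa^k\qquad(k\ge1),
$$
unique up to a sign. By uniqueness, they are compatible up to a sign with the clutching morphisms, and $\mu_k^{12}=\pm\mathrm{RR}_{k+1}\otimes\mathrm{RR}_k^{\otimes(-1)}$.

**(R2)** For smooth unpointed curves, these isomorphisms exist in every genus $g\ge0$ and commute with base change. Any conformal metric on a compact $X$ gives a Quillen metric on $\lambda_k$ and a Deligne metric on $\kappa$. For these metrics $\mathrm{RR}_k$ has norm $\exp(a_k\chi(X))$, where $a_k$ depends only on $k$.

2.3. *Eichler complex and torsion.* Let $k\ge2$, and let $V$ be the space of expressions $f(z)\,dz^{1-k}$ with $f$ a polynomial of degree $\le2k-2$. It is a representation of $PSL_2(\mathbb C)$ with invariant volume element $1\wedge z\wedge\dots\wedge z^{2k-2}$, and it defines a flat bundle on $M$.

At a cusp put $v_c=(2\pi i\,dz)^{1-k}$. Let $\mathcal B_c$ be spanned by $v_c$ in rank one, and by $v_c$ and the $1$-form $v_c'=v_c\,d(\operatorname{Im}z)/\operatorname{Im}w_c$ in rank two. The *Eichler complex* $\mathcal E_k(M)$ consists of the smooth $V$-valued forms on $M$ whose restriction to each $U_c$ lies in $\mathcal B_c$.

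The forms vanishing on $U=\bigcup U_c$ compute $H^*(M_0,M_0\cap U;V)$. The determinant of this cohomology contains the Reidemeister torsion element $\tau(M_0,M_0\cap U)$, the image of the cellular bases [Mi2]. We define, up to a sign,
$$
\tau(\mathcal E_k(M))=\tau(M_0,M_0\cap U)\otimes\bigotimes_c v_c\otimes\bigotimes_{\text{rank two}}(v_c')^{-1}\ \in\ \bigotimes_j\big(\det H^j\mathcal E_k(M)\big)^{(-1)^j}.
$$

Restrict a form to $X$, evaluate its polynomial coefficients at the point of $X$, and take the part of type $(0,*)$. This gives a map of complexes
$$
\mathrm{ev}:\mathcal E_k(M)\to\mathcal A^{0,*}(\overline X,L),
$$
because $v_c=\pm(d\zeta_c^\pm/\zeta_c^\pm)^{1-k}$ extends over $P$. When $\mathrm{ev}$ is a quasi-isomorphism, we denote by $\tau_k\in\lambda_k$ the image of $\tau(\mathcal E_k(M))$.

*Remark.* For $\Gamma=\langle z\mapsto qz\rangle$ one finds $\tau_k=\pm\prod_{0<|j|<k}(1-q^j)\,dz/z$, so that $(F_k\tau_k)^{12}=q^{-d_k}\Delta\cdot(dz/z)^{12}$. For a marked Schottky group, $\tau_k$ is the normalized basis of [MT, I], multiplied by the finite factors of their product and by a monomial in the first two multipliers.

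2.4. *Renormalized volume.* A conformal metric $h$ on $X$ is *admissible* if near each puncture $h=e^{2\phi}|dz|^2$ with $\int|\nabla\phi|^2<\infty$. It is *cylindrical* if $\phi=0$ there. The hyperbolic metric is admissible.

Let $g$ be the metric of $M$. Near $X$ there is a unique function $r$ with $|dr|=1$ such that $2e^{-r}$ is a smooth boundary defining function and $4e^{-2r}g$ induces $h$. Remove from $M$ the collar $\{r>s\}$ and the parts $\{|\operatorname{Im}z|>R\}$ of the rank one cusps. As $s\to\infty$, the remaining volume has the form $b_2e^{2s}+b_1s+b_0+o(1)$. Put
$$
\mathrm{Vol}_{\rm R}(M,h)=\lim_{R\to\infty}b_0 .
$$

In upper half-space coordinates with $h=e^{2\phi}|dz|^2$, one has $2e^{-r}=te^\phi(1-\frac14t^2|\nabla\phi|^2+O(t^3))$. So a vertical column over a compact region contributes $-\frac14\int|\nabla\phi|^2$ to $b_0$. This shows that the limit exists. With a partition of unity it also gives the usual anomaly formula: for cylindrical $h$ of curvature $K_h$,
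$$
\mathrm{Vol}_{\rm R}(M,e^{2u}h)=\mathrm{Vol}_{\rm R}(M,h)-\tfrac14\mathcal S,\qquad
\mathcal S=\int_X(|\nabla u|^2+2K_hu)\,dA_h .
$$

A cylindrical metric gives a smooth metric on $\omega$ by $\|dz\|=e^{-\phi}$, and hence a Deligne metric $\|\cdot\|_h$ on $\kappa$. For $u$ smooth on $\overline X$, replacing $h$ by $e^{2u}h$ multiplies this metric by $\exp(\mathcal S/2\pi)$. We use the same rule to define $\|\cdot\|_h$ for all admissible metrics. Thus
$$
\exp\Big(\frac2\pi\mathrm{Vol}_{\rm R}(M,h)\Big)\,\|\cdot\|_h\quad\text{does not depend on }h.\tag{2.1}
$$

2.5. *Statement of the formula.*

**Theorem 2.1.** *Let $\Gamma$ be a geometrically finite Kleinian group, non-elementary if it has cusps. Then $\mathrm{ev}$ is a quasi-isomorphism for every $k\ge2$. There is an element $\sigma\in\kappa$, unique up to a sign, such that for all $k\ge2$ and all admissible $h$:*

1. $\mathrm{RR}_k\big((F_k\tau_k)^{12}\otimes\theta\big)=\pm\sigma^{d_k}$;
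2. $\mu_k\big(F_{k+1}\tau_{k+1}\otimes(F_k\tau_k)^{-1}\big)=\pm\sigma^k$;
3. $\|\sigma\|_h=(4/e)^{\chi(X)}\exp\big(-\frac2\pi\mathrm{Vol}_{\rm R}(M,h)\big)$.

Uniqueness follows from (2) for $k=2,3$. These two cases also show that $\sigma$ is holomorphic under quasiconformal deformation, since $F_k$ and $\tau_k$ are.

Holomorphy and (3) characterize $\sigma$ on each deformation space up to a constant of modulus one. They are the properties which the exponential of $-4\pi i$ times the $PSL_2(\mathbb C)$ Chern-Simons invariant has, up to a constant, in [GM, I]. So $\sigma^{-1}$ takes the place of Ichikawa's arithmetic Chern-Simons invariant. We do not express its argument as an integral.

## 3. Regluing of determinant lines

3.1. *Fredholm operators.* Our spaces of holomorphic sections are nuclear Fréchet spaces, so $\det(1+K)$ is defined for every compact operator $K$ [Gr]. For a Fredholm operator $\delta$, put $\operatorname{Det}\delta=\det\ker\delta\otimes(\det\operatorname{coker}\delta)^{-1}$. If $\delta$ is invertible, this line has a canonical element $1_\delta$.

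If $\delta'-\delta$ is compact, there is a canonical isomorphism $\operatorname{Det}\delta'\to\operatorname{Det}\delta$ (cf. [Se]). It is transitive and compatible with exact sequences. In finite dimensions it is the identity of $\det(\text{source})\otimes\det(\text{target})^{-1}$. For invertible operators it is
$$
1_{\delta'}\mapsto\det(\delta'\delta^{-1})^{-1}\,1_\delta .\tag{3.1}
$$

Suppose only that $J\delta'-\delta$ is compact for some continuous involution $J$ of the target. We then obtain $\operatorname{Det}\delta'\cong\operatorname{Det}J\delta'\cong\operatorname{Det}\delta$. *Up to a sign, this is independent of $J$.* Indeed, for another choice $J'$ the difference $J-J'$ is compact, and $\det(JJ')=\det(J'J)=\det(JJ')^{-1}$.

3.2. *Regluing.* Let $A$ be a finite disjoint union of round annuli, each with a coordinate $\zeta$. Let $\Sigma$ be a Riemann surface consisting of a compact part and four copies of $A$. Two *positive* copies are attached along their inner circles, and two *negative* copies along their outer circles. We assume that $\zeta$ extends holomorphically across these circles.

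There are two ways to identify the positive copies with the negative ones. They give compact surfaces $X_1$ and $X_\iota$, where $\iota\in GL_2(\mathbb C)$ is the transposition.

Let $k\ge1$, and let $r_\pm:H^0(\Sigma,L)\to H^0(A,L)^{\oplus2}$ be the restrictions. For $u\in GL_2(\mathbb C)$ put $\delta_u=r_+-ur_-$. The Mayer-Vietoris sequence gives
$$
\lambda_k(X_u)=\operatorname{Det}\delta_u\otimes\det H^1(\Sigma,L)^{-1}\qquad(u=1,\iota).
$$
Let $\Pi_+$ and $\Pi_-$ project a Laurent series onto its nonnegative and negative powers. The operators $\Pi_-r_+$ and $\Pi_+r_-$ are compact, so
$$
\tilde\delta_u=(\Pi_++u^{-1}\Pi_-)\,\delta_u=\Pi_+r_+-\Pi_-r_--u\,\Pi_+r_-+u^{-1}\Pi_-r_+
$$
differs from $\delta_1$ by a compact operator. By 3.1 we obtain the *regluing isomorphism*
$$
\epsilon_k:\lambda_k(X_\iota)\to\lambda_k(X_1).
$$

**Proposition 3.1.** *Let $h$ be a conformal metric on $\Sigma$ which is the same on the four copies of $A$. Then $\epsilon_k$ is an isometry for the Quillen metrics.*

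*Proof.* Put $p=(1-\iota)/2$ and $u=e^{isp}$ for $0\le s\le\pi$. Let $D_s$ be the operator $\bar\partial$ on smooth sections $f$ over $\Sigma$ with $r_+f=ur_-f$. Since $u$ is unitary, $\operatorname{Det}D_s$ has a Quillen metric. Let $\nu(s)$ be the logarithm of the norm of the isomorphism $\operatorname{Det}D_s\to\operatorname{Det}D_0$ given by $\tilde\delta_u$. We claim that $\nu'(s)$ depends only on $s$ and $(A,h)$.

Suppose first that $D_s$ is invertible. In the frame of the positive copies, the kernel of $D_s^{-1}$ on $A\times A$ is
$$
\frac1\pi\Big(\frac1{\zeta-\zeta'}+\mathcal R(\zeta,\zeta')\Big).
$$
Here $\mathcal R$ is a holomorphic $2\times2$ matrix, and the singular term occurs only within one annulus. By Cauchy's formula, $C=r_+\delta_u^{-1}$ is given by
$$
Cf=\Pi_+f-\frac1{2\pi i}\oint\mathcal R(\cdot,\zeta')f(\zeta')\,d\zeta' .
$$
Since $ur_-\delta_u^{-1}=C-1$, we get
$$
\operatorname{tr}\Big(\frac{d\tilde\delta_u}{ds}\tilde\delta_u^{-1}\Big)=-i\operatorname{tr}\big(p(C-\Pi_+)\big)=\frac1{2\pi}\oint\operatorname{tr}\big(p\,\mathcal R(\zeta,\zeta)\big)\,d\zeta=:I(s).
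$$

Let $\eta$ be a real function on $A$, equal to $0$ near the inner circles and to $1$ near the outer ones. The unitary gauge transformation $e^{is\eta p}$ turns $D_s$ into $D_0+is\,\bar\partial\eta\,p$. By Quillen's variation formula [Q], the derivative of $\log\det D_s^*D_s$ is twice the real part of the trace of $i\,\bar\partial\eta\,p$ against the heat-regularized diagonal of $D_s^{-1}$.

Over $A$ we are dealing with a $\bar\partial$-operator on a hermitian bundle of rank two. By locality of the heat expansion, the singular term contributes a quantity depending only on $s$ and $(A,h)$. By Stokes' theorem, $\mathcal R$ contributes
$$
2\operatorname{Re}\frac i\pi\int_A\frac{\partial\eta}{\partial\bar\zeta}\operatorname{tr}\big(p\,\mathcal R(\zeta,\zeta)\big)\,d^2\zeta=2\operatorname{Re}I(s).
$$
The Quillen norm of $1_{D_s}$ is $(\det D_s^*D_s)^{-1/2}$. So (3.1) gives $\nu'(s)=\frac12\frac d{ds}\log\det D_s^*D_s-\operatorname{Re}I(s)$, and the claim follows in this case.

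In general, near a given $s$, replace $D_s$ by an invertible operator $\hat D_s(f,x)=(D_sf+ax,\,bf)$. Here $x$ lies in a finite-dimensional space, and $a,b$ are smoothing operators of finite rank, independent of $s$. By unique continuation, their kernels can be supported away from $A$. The Quillen norm of $1_{\hat D_s}\in\operatorname{Det}D_s$ is $(\det\hat D_s^*\hat D_s)^{-1/2}$. Replace $H^0(\Sigma,L)$ by the space of solutions on $\Sigma$ of $\bar\partial f+ax=0$, $bf=0$; this is a finite-dimensional change independent of $s$. The computation above then applies without change, which proves the claim.

Hence the norm of $\epsilon_k$ depends only on $(A,h)$. We compute it when $\Sigma$ is a union of discs, one for each annulus of each copy, with the same metric on the two families of negative discs. Exchanging these families is an isometry $X_\iota\to X_1$. The operators split according to the powers of $\zeta$. On powers outside $[0,2k-2]$, the operators $\tilde\delta_\iota$ and $\delta_1$ coincide and are invertible. On the remaining finite-dimensional part the exchange has determinant $\pm1$. So $\pm\epsilon_k$ is induced by the exchange, and has norm one. $\square$

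**Proposition 3.2.** *There is an isomorphism $\epsilon:\kappa(X_\iota)\to\kappa(X_1)$, isometric for every $h$ as above, such that for all $k\ge1$,*
$$
\mathrm{RR}_k\circ\epsilon_k^{\otimes12}=\pm\,\epsilon^{\otimes d_k}\circ\mathrm{RR}_k,\qquad
\mu_k\circ\big(\epsilon_{k+1}\otimes\epsilon_k^{\otimes(-1)}\big)=\pm\,\epsilon^{\otimes k}\circ\mu_k .
$$

*Proof.* Fix the signs of $\mathrm{RR}_k$ and $\mu_k$ in each genus, and an order of the components. Define $\epsilon$ by the first identity for $k=1$. Since $\chi(X_1)=\chi(X_\iota)$, Proposition 3.1 and (R2) show that $\epsilon$ is an isometry. They also show that the ratio $c(\Sigma)$ of the two sides of either identity has modulus one. All the constructions commute with complex conjugation, so the mirror image $\Sigma^-$ satisfies $c(\Sigma^-)=\overline{c(\Sigma)}$.

By the classification of surfaces, $\Sigma$ has an orientation-reversing diffeomorphism equal to $\zeta\mapsto\bar\zeta$ near each closed annulus. Thus $\Sigma^-$ is the deformation of $\Sigma$ by a smooth Beltrami differential $\beta$ supported away from the annuli. Deform $\Sigma$ by $t\beta$ for $|t|<1/\|\beta\|_\infty$. The operators $\hat D_s$ and their inverse kernels depend holomorphically on $t$, and therefore so do $\epsilon_k$ and $c$. A holomorphic function of modulus one is constant. Hence $c(\Sigma)=\overline{c(\Sigma)}$, and $c(\Sigma)=\pm1$. $\square$

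## 4. Convex cocompact groups

4.1. *Cutting along a surface.* Let $\Gamma$ be convex cocompact. Let $S\subset M$ be a connected, properly embedded, two-sided, non-separating incompressible surface with $\partial S\ne\emptyset$. Let $N$ be $M$ cut along $S$, and put $\Gamma'=\pi_1N$ and $H=\pi_1S$. By a theorem of Thurston [Mo, Proposition 7.1], these subgroups are convex cocompact. Denote their manifolds by $M'$, $M_H$ and their boundaries by $X'$, $X_H$.

The surface $S$ lifts to $M_H$ and divides it into two parts $E_\pm$. Both are homeomorphic to $S\times[0,1]$, by [H, Chapter 10] or, for a disc, by irreducibility. Attaching $E_+$ and $E_-$ to the two copies of $S$ in $N$ gives $M'$. In particular $M'$ is homeomorphic to $N$.

Choose an open collar $S^\circ$ of $S$ meeting $X$ in annuli $A$ with disjoint analytic boundaries. A superscript $\circ$ means that a piece is enlarged by this collar. Then $M\sqcup M_H$ and $M'$ are the two gluings of
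$$
\mathcal P=N^\circ\sqcup E_+^\circ\sqcup E_-^\circ .
$$
The conformal boundary $\Sigma$ of $\mathcal P$ is as in 3.2, with $X_1=X\sqcup X_H$ and $X_\iota=X'$.

We call the lifts of $S$ to $\mathbb H^3\cup\Omega$ *walls*. They are the edges of a tree on which $\Gamma$ acts. Each wall has two *sides* $B$ and $B^*$. Let $D_B$ be the complement in $\mathbb P^1$ of the closure of $B^*$.

For the sides $B_\pm$ of the wall stabilized by $H$, the set $D_{B_\pm}$ is the universal cover of the interior $Y_\pm$ of $E_\pm\cap X_H$. So every $D_B$ is a simply connected domain. Let $\varrho_B$ be its Poincaré density.

Write $B\prec_nB'$ if $B\subsetneq B'$ and exactly $n-1$ walls separate their walls. Let
$$
\mathcal W=\mathcal W_+\oplus\mathcal W_-,\qquad\mathcal W_\pm=H^0(Y_\pm^\circ,\omega^k).
$$
An element of $\mathcal W$ is the same as a $\Gamma$-equivariant family of $k$-differentials $\varphi_B$ on the domains $D_B^\circ$. We define the transfer operator by
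$$
(T\varphi)_B=\sum_{B\prec_1B'}\varphi_{B'} .
$$

**Proposition 4.1.** *For $k\ge2$, the operator $T$ is compact on $\mathcal W$, and*
$$
F_k(\Gamma)\,F_k(H)=F_k(\Gamma')\det(1-T).
$$

*Proof.* Put $\Gamma_n(B,B')=\{\gamma\in\Gamma:\gamma B\prec_nB'\}$. Let $O\subset D_B^\circ$ be a disc disjoint from its translates under the stabilizer of $B$. The discs $\gamma O$, for $\gamma\in\Gamma_n(B,B')$, are pairwise disjoint and lie in $D_{B'}$ outside the collar. By the Schwarz lemma, $\gamma^*\varrho_{B'}$ is at most the Poincaré density of $O$. Since $k\geq 2$, the mean value inequality gives
$$
|\gamma^*\varphi(z)|\le C_O\int_{\gamma O}|\varphi|\,\varrho_{B'}^{2-k}\tag{4.1}
$$
for $z$ in the disc of half the radius, and for every holomorphic $k$-differential $\varphi$ on $D_{B'}$.

Summing (4.1) shows that $T\varphi$ converges, and is controlled by the values of $\varphi$ on the compact sets $Y_\pm-A$. Hence $T$ is compact and factors through the Hilbert space of square-integrable holomorphic $k$-differentials on $Y_+\sqcup Y_-$. On that space it is of trace class, with the same determinant.

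Let $\mathcal K$ be the reproducing kernel for $k$-differentials on $D_B$. The reproducing kernel of $D_B/H$ is its Poincaré series (cf. [Kr]). Therefore
$$
\operatorname{tr}T^n=\sum_{B=B_\pm}\int_{D_B/H}\ \sum_{\gamma\in\Gamma_n(B,B)}\mathcal K(\gamma z,z)\,\gamma'(z)^k\,\varrho_B(z)^{2-2k}\,d^2z .\tag{4.2}
$$
The integral $\int_{D_B}|\mathcal K(\cdot,z)|\varrho_B^{2-k}$ is a constant times $\varrho_B(z)^k$. So by (4.1), on a fundamental domain, the sum of the absolute values in (4.2) is at most a constant times $\varrho_B^{2-k}$, which is bounded. Thus (4.2) converges absolutely.

Let $\gamma\in\Gamma_n(B,B)$. No nontrivial power of $\gamma$ lies in $H$. It follows that $\gamma$ commutes with no nontrivial element of $H$. Since $H$ is convex cocompact, it also follows that the attractive fixed point $a$ of $\gamma$ is not a limit point of $H$. The boundary of $D_B$ lies in the union of $\Omega$ and the limit set of $H$, and $\gamma D_B\subset D_B$. Hence $a\in D_B$.

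We may therefore unfold (4.2) into a sum of integrals over $D_B$, one for each $H$-conjugacy class in $\Gamma_n(B,B)$. Identify $(D_B,a)$ with the unit disc and its center. Then $\mathcal K(z,z')=\sum_mz^m\bar z'^m/\|z^m\|^2$, and the coefficient of $z^m$ in $\gamma(z)^m\gamma'(z)^k$ is $q_\gamma^{m+k}$. Integrating over concentric discs shows that the integral equals $q_\gamma^k/(1-q_\gamma)$.

For $\gamma\ne1$, let $m(\gamma)$ be the index of $\langle\gamma\rangle$ in its centralizer $C(\gamma)$. If $\gamma$ translates the tree by $n$, then the sides $B$ with $\gamma B\prec_nB$ correspond to the edges of its axis. They form $n/m(\gamma)$ orbits under $C(\gamma)$. Hence $-\sum_n\frac1n\operatorname{tr}T^n$ is the part of the absolutely convergent series
$$
\log F_k(\Gamma)=-\sum_{[\gamma]\ne1}\frac1{m(\gamma)}\frac{q_\gamma^k}{1-q_\gamma}
$$
coming from the conjugacy classes which fix no vertex. The exponential of this part is $\det(1-T)$.

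Now suppose that $\gamma\neq1$ fixes a vertex. The $C(\gamma)$-orbits of its fixed vertices correspond to the conjugacy classes of $\Gamma'$ contained in $[\gamma]$. The orbits of its fixed edges correspond in the same way to classes of $H$. These classes are finite in number, since they have the same multiplier. So the fixed subtree is finite and has Euler characteristic $1$. Counting its orbits under $C(\gamma)/\langle\gamma\rangle$ gives
$$
\sum\frac1{m_{\Gamma'}}-\sum\frac1{m_H}=\frac1{m(\gamma)},
$$
where the sums run over these classes, with indices computed in $\Gamma'$ and $H$. Thus the remaining part of the series is $\log F_k(\Gamma')-\log F_k(H)$. $\square$

4.2. *Change of the torsion.*

**Proposition 4.2.** *If $\mathrm{ev}$ is a quasi-isomorphism for $\Gamma'$ and $H$, then it is one for $\Gamma$, and*
$$
\epsilon_k(\tau_k(\Gamma'))=\pm\det(1-T)\ \tau_k(\Gamma)\otimes\tau_k(H).
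$$

*Proof.* For each piece $E$ under consideration, let $\mathcal Q(E)$ be the cone of $\mathrm{ev}$ on $E$, and put $W(E)=H^0\mathcal Q(E)$. If $E$ is connected, a closed $V$-valued $1$-form has a primitive on its universal cover. This identifies $W(E)$ with the space of *Eichler integrals*: holomorphic sections $f$ of $L$ on the conformal boundary of that cover with $\gamma^*f-f\in V$ for all $\gamma\in\pi_1E$, taken modulo $V$.

The cohomology of $\mathcal Q(S^\circ)$ lies in degree $0$, because $H^0(S,V)$ injects into $H^0(A,L)$ and $H^1(A,L)=H^2(S,V)=0$. By hypothesis $\mathcal Q(M')$ and $\mathcal Q(M_H)$ are acyclic. The Mayer-Vietoris sequences therefore give three facts:

- the cohomology of $\mathcal Q(\mathcal P)$ lies in degree $0$;
- $\delta_\iota:W(\mathcal P)\to W(S^\circ)^{\oplus2}$ is invertible;
- $W(S^\circ)=W(E_+^\circ)\oplus W(E_-^\circ)$.

Since $D_B^\circ$ is simply connected, Bol's operator $f\mapsto f^{(2k-1)}dz^k$ identifies $W(E_\pm^\circ)$ with $\mathcal W_\pm$. Hence $W(S^\circ)=\mathcal W$.

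We next construct Eichler integrals on $N^\circ$. Fix a lift $\tilde N$ of $N$, and choose the coordinate so that $\infty$ lies in $\tilde N\cap\Omega$ outside the closed collars. Let $B$ run over the sides which contain $\tilde N$ and whose wall bounds $\tilde N$. Let $l_B$ be the diameter of $\mathbb P^1-D_B$, and let $z_B$ be a point of this set.

By Koebe's theorem, $l_B\le C\varrho_B(\infty)$, where $\varrho_B(\infty)$ is computed in the coordinate $1/z$. The images of a small disc $O$ about $\infty$ under the coverings $D_B\to Y_\pm$ are disjoint and miss $A$. Since $\varrho_B^2$ is subharmonic,
$$
\sum_Bl_B^2\le C'\sum_B\int_O\varrho_B^2<\infty .
$$

Let $\varphi\in\mathcal W$. Then $|\varphi_B|\le C_\varphi\varrho_B^k$, and the Schwarz lemma gives $\varphi_B=O(l_B^k|z-z_B|^{-2k})$ for $|z-z_B|\ge2l_B$. The $(2k-1)$-fold primitive $f_B$ of $\varphi_B$ which vanishes at $\infty$ is therefore $O(l_B^k/|z-z_B|)$ in that region.

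It follows that $f=\sum_Bf_B$ converges absolutely and locally uniformly on the conformal boundary of $\tilde N^\circ$. The group $\Gamma'$ permutes the terms modulo $V$, so $f\in W(N^\circ)$. If one term $f_B$ is omitted, the series converges on $D_{B^*}^\circ$ to a primitive of $(T\varphi)_{B^*}$. So the restrictions of $f$ to the two collars are
$$
r_+f=\varphi_++(T\varphi)_-,\qquad r_-f=\varphi_-+(T\varphi)_+ .
$$

Let $a\in\mathcal W=W(E_+^\circ)\oplus W(E_-^\circ)$. Let $\varsigma$ act by $\pm1$ on $\mathcal W_\pm$, and let $J$ exchange the two copies of $\mathcal W_-$ in $\mathcal W^{\oplus2}$. Then
$$
\delta_1(f,a)=\varsigma\,(\varphi-T\varphi,\ a),\qquad J\delta_\iota(f,a)=\varsigma\,(\varphi,\ a-T\varphi).\tag{4.3}
$$
Since $\delta_\iota$ is invertible, the second formula shows that $\varphi\mapsto f$ is an isomorphism onto $W(N^\circ)$. By Proposition 4.1 we have $\det(1-T)\ne0$, so $\delta_1$ is invertible too. Hence $\mathcal Q(M)$ is acyclic, which is the first assertion.

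For the second assertion, observe that $\delta_1$ and $\delta_\iota$ both map the first of the following exact sequences to the second:
$$
0\to H^0(\mathcal P,V)\to H^0(\Sigma,L)\to W(\mathcal P)\to H^1(\mathcal P,V)\to H^1(\Sigma,L)\to0,
$$
$$
0\to H^0(S,V)^{\oplus2}\to H^0(A,L)^{\oplus2}\to W(S^\circ)^{\oplus2}\to H^1(S,V)^{\oplus2}\to0 .
$$
Taking determinants, for $u=1,\iota$ we get
$$
\lambda_k(X_u)=\operatorname{Det}(\delta_u|_{W(\mathcal P)})\otimes\det H^*(\mathcal P,V)\otimes\det H^*(S,V)^{-2}.
$$
By the multiplicativity of torsion [Mi2], the torsion element of the glued manifold corresponds to $\pm1_{\delta_u}\otimes\tau(\mathcal P)\otimes\tau(S)^{-2}$.

Change the projection $\Pi_-$ by an operator of finite rank so that it kills $H^0(S,V)$. Extend it to $W(S^\circ)$ by zero on a finite-dimensional complement. The corresponding involution acts on the whole second sequence, trivially on its finite-dimensional terms. So $\pm\epsilon_k$ is the isomorphism of 3.1 on the factor $\operatorname{Det}(\delta_u|_{W(\mathcal P)})$, and the identity on the other factors.

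By 3.1 we may compute this isomorphism, up to a sign, with the involution $J$. By (3.1) and (4.3), it sends $1_{\delta_\iota}$ to $\pm\det(1-T)\,1_{\delta_1}$. $\square$

4.3. *Induction on a hierarchy.*

**Proposition 4.3.** *Theorem 2.1 holds for convex cocompact groups.*

*Proof.* First let $\Gamma$ be trivial. Then $F_k=1$, the map $\mathrm{ev}$ is a quasi-isomorphism, and $\tau_k$ generates $\lambda_k(\mathbb P^1_{\mathbb Z})$. So (1) and (2) hold for a generator $\sigma$ of $\kappa(\mathbb P^1_{\mathbb Z})$.

For the round metric of curvature $1$, the sheaf $\omega$ is $\mathcal O(-2)$ with half of its Fubini-Study norm. The arithmetic self-intersection of $\mathcal O(1)$ is $1/2$, so that of $\omega$ is $2-4\log2$. Thus $\|\sigma\|=(4/e)^2$. A ball of radius $s$ has volume $\pi(\sinh2s-2s)$, so $\mathrm{Vol}_{\rm R}=0$. With (2.1), this proves (3).

Next suppose, in the situation of 4.1, that the theorem holds for $\Gamma'$ and $H$. Propositions 4.1 and 4.2 give
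$$
\epsilon_k\big(F_k\tau_k(\Gamma')\big)=\pm F_k\tau_k(\Gamma)\otimes F_k\tau_k(H).
$$
Define $\sigma(\Gamma)$ by $\epsilon(\sigma(\Gamma'))=\sigma(\Gamma)\otimes\sigma(H)$. Then (1) and (2) follow from Proposition 3.2.

Take $h$ as in Proposition 3.1. The manifolds $M'$ and $M\sqcup M_H$ consist of the same pieces, and $r$ is determined locally by $h$. Hence
$$
\mathrm{Vol}_{\rm R}(M',h)=\mathrm{Vol}_{\rm R}(M,h)+\mathrm{Vol}_{\rm R}(M_H,h),\qquad\chi(X')=\chi(X)+\chi(X_H).
$$
Since $\epsilon$ is an isometry, (3) holds for this $h$, and by (2.1) for every $h$.

Cutting along discs, for which $H$ is trivial, now proves the theorem whenever $M$ is a handlebody. In general, $M$ is compact, orientable and irreducible with nonempty boundary. By [Wa, Theorem 1.2] it is reduced to a ball by finitely many cuts along surfaces $S$ as in 4.1. At each cut, $M_H\cong S\times[0,1]$ is a handlebody and $M'\cong N$ needs one cut fewer. The proposition follows by induction. $\square$

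## 5. Groups with cusps

5.1. *Continuity of the product.* We say that geometrically finite groups $\Gamma_n$, with manifolds $M_n$ and boundaries $X_n$, *approximate* $\Gamma$ if there are homomorphisms $\pi_n:\Gamma\to\Gamma_n$ tending to the inclusion with the following property. For every choice of $M_0$ and all large $n$, there is an embedding $(M_0,M_0\cap X)\to(M_n,X_n)$ such that:

- its $\pi_n$-equivariant lift tends to the identity, smoothly on compact sets;
- its complement consists of product neighborhoods of cusps and of solid tori about closed geodesics whose lengths tend to $0$.

We call these geodesics the *cores*. Let $F_k^\flat(\Gamma_n)$ be the product with the cores omitted.

**Proposition 5.1.** *If the groups $\Gamma_n$ approximate $\Gamma$, then $F_k^\flat(\Gamma_n)\to F_k(\Gamma)$ for all $k\ge2$.*

*Proof.* Fix $M_0$. A primitive closed geodesic of $M_n$ which is not a core meets the image of $M_0$. It avoids every hyperbolic half-space spanned by a disc in the domain of discontinuity. For large $n$, such half-spaces cover a fixed neighborhood of $M_0\cap X$. So the geodesic meets the image of a fixed compact subset of the interior of $M$.

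It follows that the geodesics of length at most $l$, other than the cores, stay in a compact set on which the metrics converge. For $l$ outside the length spectrum of $M$ and $n$ large, they correspond bijectively to those of $M$, and their multipliers converge. It also follows that every primitive class other than the cores has a representative $\gamma\in\Gamma_n$ with $|q_\gamma|\le Ce^{-d(o,\gamma o)}$. Here $o$ is the center of the ball model and $C$ is independent of $n$.

It remains to bound the tails of $\sum|q_\gamma|^2$ uniformly. Take a small disc $O\subset\Omega$; its $\Gamma_n$-translates are disjoint for large $n$. The spherical derivative of $\gamma$ is everywhere at least $e^{-d(o,\gamma o)}$, so
$$
e^{-2d(o,\gamma o)}\le\operatorname{area}(\gamma O)/\operatorname{area}(O).
$$
The limit set of $\Gamma$ has area zero [Ah]. Given $\varepsilon>0$, choose a compact set $K\subset\Omega$ whose complement has area less than $\varepsilon$. Our maps are embeddings whose lifts tend to the identity. So there is a finite set $\Phi\subset\Gamma$ such that, for large $n$, the disc $\gamma O$ misses $K$ whenever $\gamma\notin\pi_n(\Phi)$. These elements contribute at most $C^2\varepsilon/\operatorname{area}(O)$, while the elements of $\pi_n(\Phi)$ have bounded length. $\square$

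5.2. *Cusps of rank two.*

**Proposition 5.2.** *Theorem 2.1 holds if all cusps of $\Gamma$ have rank two.*

*Proof.* We use Thurston's Dehn filling theorem, in the form for geometrically finite groups due to Bonahon-Otal and Comar ([BO, Co]; see also [ACM]). For large $n$, the filling of all cusps along the curves $\alpha_c^n\beta_c$ is the manifold $M_n$ of a convex cocompact group $\Gamma_n$, and these groups approximate $\Gamma$. The smooth convergence up to $X$ comes from the Ehresmann-Thurston deformation of the compact manifold $M_0$. At each cusp,
$$
\pi_n(\alpha_c)=\exp\xi_n,\qquad\pi_n(\beta_c)=\exp(w_n\xi_n),\qquad\xi_n\to\partial/\partial z,\quad w_n\to w_c .
$$
The filling equation says that the core $\pi_n(\alpha_c)$ has multiplier
$$
q_n=\exp\big(-2\pi i/(n+w_n)\big).
$$

Transport the structures of $X_n$ to $X$, and choose conformal metrics $h_n$ converging smoothly to $h$. The contribution of $M_0$ to the renormalized volume converges. Each solid torus has volume at most half the area of its boundary, and this area is arbitrarily small when $M_0$ is large. Hence $\mathrm{Vol}_{\rm R}(M_n,h_n)\to\mathrm{Vol}_{\rm R}(M,h)$. By Proposition 4.3, a subsequence of $\sigma(\Gamma_n)$ converges to an element $\sigma$ satisfying (3).

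Triangulate $M_0$. On the torus $\partial U_c$, fix cocycles $\alpha^*,\beta^*$ dual to $\alpha_c,\beta_c$. The vector $v_n=(\xi_n/2\pi i)^{k-1}$ is invariant under the holonomy of this torus, and tends to $v_c$. Let $\mathcal C_n$ be the complex of $\pi_n$-twisted cochains on $M_0$ whose restriction to each torus lies in the span of
$$
v_n\quad\text{and}\quad v_n(\beta^*-\alpha^*/n).
$$
We base it by these elements and by the cells outside the tori. As $n\to\infty$, it converges to a based complex $\mathcal C_\infty$ which computes the cohomology and the torsion of $\mathcal E_k(M)$.

The two displayed cocycles extend over the solid torus and form a basis of its cohomology. So $\mathcal C_n$ computes $H^*(M_n,V)$. Let $\tau_{k,n}\in\lambda_k(X_n)$ be the image of its torsion element. The core acts on $V$ with eigenvalues $q_n^j$ for $|j|<k$, and $\beta^*-\alpha^*/n$ takes the value $-1/n$ on it. In this basis, the torsion of the solid torus is therefore $\pm n^{-1}\prod_{0<|j|<k}(1-q_n^j)$. Each core occurs in $F_k$ with both orientations, so
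$$
F_k\tau_k(\Gamma_n)=\pm F_k^\flat(\Gamma_n)\,\tau_{k,n}\prod_cq_n^{-k(k-1)/2}\,y_n,\qquad y_n=\frac1n\prod_{m\ge1}(1-q_n^m)^2 .\tag{5.1}
$$
Here $q_n\to1$, and $y_n$ does not depend on $k$. By the modularity of $\Delta$,
$$
y_n^{12}=\frac{\Delta\big(-1/(n+w_n)\big)}{n^{12}\,q_n}=\frac{(1+w_n/n)^{12}}{q_n}\,\Delta(w_n)\ \longrightarrow\ \Delta(w_c).\tag{5.2}
$$
Formula (1) for $\Gamma_n$, together with Proposition 5.1, now shows that $\tau_{k,n}$ stays bounded away from $0$ and $\infty$.

We deduce that $\mathrm{ev}$ is a quasi-isomorphism for $\Gamma$. Use a fixed partition of unity to turn cochains into forms. Since $H^0(X_n,L)=0$, the map $\mathrm{ev}$ becomes a map $\mathcal C_n\to H^1(X_n,L)[-1]$ of finite-dimensional complexes, and these maps converge. Their cones are acyclic for finite $n$.

We have $H^0\mathcal C_\infty=0$ because $\Gamma$ is non-elementary, and $H^3\mathcal C_\infty=0$ because $X\ne\emptyset$. So the limit cone has cohomology only in degrees $0$ and $1$, of the same dimension $d$. By Gaussian elimination, the $n$th cone splits into a complex whose torsion has a finite nonzero limit and a map $\mathbb C^d\to\mathbb C^d$ which tends to $0$. If $d>0$, then $\tau_{k,n}$ tends to $0$ or $\infty$, a contradiction.

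Hence $\mathrm{ev}$ is a quasi-isomorphism, and $\tau_{k,n}\to\pm\tau_k(\Gamma)$. Passing to the limit in (1) and (2), by means of (5.1) and (5.2), proves the proposition. $\square$

5.3. *Cusps of rank one.*

*Proof of Theorem 2.1.* Let $n>2R+2$. At each cusp of rank one, remove the regions $\{|\operatorname{Im}z|>n/2\}$ from $M$, and glue the two new faces by $z\mapsto z+in$. By the combination theorem [Ma], the result is the manifold $M_n$ of the group $\Gamma_n$ generated by $\Gamma$ and these translations. All its cusps have rank two, and the new ones have $w_c=in$. The groups $\Gamma_n$ approximate $\Gamma$, and Proposition 5.2 applies to them.

Consider the family of stable curves over a polydisc obtained from $\overline X$ by the plumbing equations $\zeta_c^+\zeta_c^-=t_c$. Its fiber at $t_c=e^{-2\pi n}$ is $X_n$. Its central fiber $X_\infty$ is $\overline X$ with the paired points of $P$ identified. The clutching isomorphisms [K] give
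$$
\kappa(X_\infty)=\kappa(X),\qquad\lambda_k(X_\infty)=\lambda_k(X),\qquad\mathcal O(-\partial)|_{X_\infty}=\psi .
$$
The second of these comes from the exact sequence
$$
0\to\bigoplus_{\text{rank one}}\mathbb C\,v_c\to H^1(X_\infty,L)\to H^1(\overline X,L)\to0 .\tag{5.3}
$$
The third sends $\prod t_c$ to $\bigotimes d\zeta_c^+\otimes d\zeta_c^-$. Since $\Delta(in)\sim e^{-2\pi n}$, we have $\theta(\Gamma_n)\to\theta(\Gamma)$ in the line bundle $\mathcal O(-\partial)$.

Let $h$ be a metric equal to $|dz|^2$ in the cusp regions. It descends to $X_n$, and by the definitions
$$
\mathrm{Vol}_{\rm R}(M_n,h)=\mathrm{Vol}_{\rm R}(M,h),\qquad\chi(X_n)=\chi(X).
$$
The Deligne metric is continuous at $t=0$. Indeed, it is computed from sections with divisors away from the nodes, by integrating against a curvature form which vanishes near the nodes. So a subsequence of $\sigma(\Gamma_n)$ converges to some $\sigma\in\kappa(X)$. By (2.1), this element satisfies (3).

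For each cusp of rank one, let $\eta_c$ be a function of $\operatorname{Im}z$ which rises from $0$ to $1$ inside $(R,R+1)$. The image of $U_c$ in $M_n$ is a product neighborhood of the new cusp. On it, $d\eta_c$ is cohomologous to $d(\operatorname{Im}z)/n$. Hence there is a quasi-isomorphism, preserving torsion elements,
$$
\mathcal E_k(M_n)\simeq\mathcal E_k(M)\oplus\bigoplus_{\text{rank one}}\mathbb C\,v_c\,d\eta_c .
$$
In particular, the cohomology of $\mathcal E_k(M)$ lies in degree one.

Choose closed forms representing a basis of $H^1\mathcal E_k(M)$ whose exterior product is $\tau(\mathcal E_k(M))^{-1}$, and add the forms $v_c\,d\eta_c$. Their images under $\mathrm{ev}$ are independent of $t$ and are supported away from the nodes. So they define holomorphic sections of the vector bundle $H^1(\,\cdot\,,L)$ over the whole polydisc. The exterior product $\Xi$ of these sections is a holomorphic section of $\lambda_k^{-1}$, and its value at $X_n$ is $\pm\tau_k(\Gamma_n)^{-1}$.

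The isomorphism $\mathrm{RR}_k$ extends over $t=0$ by (R1). Formula (1) for $\Gamma_n$ and Proposition 5.1 therefore show that $\Xi(0)\ne0$. On $X_\infty$, the class of $v_c\,\bar\partial\eta_c$ is the image of $\pm v_c$ in (5.3). So the remaining classes form a basis of $H^1(\overline X,L)$. This means that $\mathrm{ev}$ is a quasi-isomorphism for $\Gamma$, and that $\Xi(0)=\pm\tau_k(\Gamma)^{-1}$.

Finally let $n\to\infty$ in (1) and (2) for $\Gamma_n$. Since $\mathrm{RR}_k$ and $\mu_k$ are compatible with clutching, we obtain (1) and (2) for $\Gamma$. $\square$

## 6. Selberg and Ruelle zeta values

6.1. *Holomorphic factorization for punctured surfaces.* Let $\Gamma$ be non-elementary and geometrically finite. Give $X$ its hyperbolic metric, and write $\mathrm{Vol}_{\rm R}(M)$ for the corresponding volume. Let $Z_X(s)$ be the product of the Selberg zeta functions of the components of $X$.

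We metrize $\psi$ so that the differentials of the standard hyperbolic cusp coordinates have norm one. We metrize $\lambda_k$ by the Petersson norm, written in Fuchsian coordinates as
$$
\|\varphi\|^2=\frac{2^{2k-3}}{\pi^2(2k-2)!}\int_X|\varphi|^2y^{2k-2}\,dx\,dy .
$$
Put $C_k=\prod_{j=0}^{2k-2}j!$.

**Theorem 6.1.** *For every $k\ge2$,*
$$
Z_X(k)=C_k^{-\chi(X)}(2\pi)^{(k-1)|P|}\ \|\tau_k\|^2\,\|\theta\|^{1/6}\exp\Big(\frac{d_k}{3\pi}\mathrm{Vol}_{\rm R}(M)\Big)\,|F_k(\Gamma)|^2 .
$$

*Proof.* We first compute the invariants of a Fuchsian group which uniformizes a component $Y$ of $X$ with $n$ punctures. Its conformal boundary is the union of $Y$ and its mirror image, and we have $F_k=Z_Y(k)$ and $\|\theta\|=1$.

The function $r$ is the distance to the invariant plane. Over a region of area $a$ in this plane, the set $\{r\le s\}$ has volume $a(s+\frac12\sinh2s)$, with no constant term. By scaling, truncating the cusps by vertical planes instead changes the constant term by $O(1/R)$. So $\mathrm{Vol}_{\rm R}=0$.

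For the torsion we use duality, as in [Wi]. The symmetric form $b(f,g)=\sum_j(-1)^jf^{(j)}g^{(2k-2-j)}$ on $V$ is invariant, and has determinant $\pm C_k^2$ on the monomials. For the moment, divide the volume element of $V$ by $C_k$, and replace each $v_c$ by the polynomial $v=1$.

The operator $f(z)\mapsto f(z+1)-f(z)$ is triangular on the monomials. From this one reads off that the torsion of a cusp circle is
$$
\pm\,v\otimes(v^\vee)^{-1},\qquad v^\vee=z^{2k-2}/(2k-2)!,\qquad b(v^\vee,v)=1 .\tag{6.1}
$$
So the torsion element of the Eichler complex has the two expressions
$$
\tau(M_0,M_0\cap U)\otimes\bigotimes_cv=\pm\,\tau(M_0)\otimes\bigotimes_cv^\vee .\tag{6.2}
$$
The pair $(M_0,M_0\cap U)$ is the product of an interval with a compact surface and its boundary. By duality for Reidemeister torsion [Mi1] on that surface, the two sides of (6.2) pair to $\pm1$. Thus the cup product on $H^1\mathcal E_k(M)$ has determinant $\pm1$ in a basis of torsion one.

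Denote the variable of a polynomial by $\mathsf z$, so that $b(f,(\mathsf z-z)^{2k-2})=(2k-2)!\,f(z)$. The transpose of $\mathrm{ev}$ therefore sends a cusp form $\varphi$ to its Eichler-Shimura class
$$
\frac{\varphi(z)\,(\mathsf z-z)^{2k-2}\,dz}{2\pi i\,(2k-2)!}.
$$
Two such classes have cup product zero. The cup product of one with the conjugate of another is their Petersson product, up to a fixed constant of modulus one. So the modified torsion has norm one. Restoring the normalizations gives
$$
\|\tau_k\|=C_k^{\chi(Y)}(2\pi)^{(1-k)n}.
$$

Let $\mathcal N$ be the norm of $\mathrm{RR}_k$ at $X$ for the present metrics. It depends only on $X$, and is the same for the mirror image of $X$. Theorem 2.1, applied to $\Gamma$ and to the Fuchsian groups of all components of $X$, gives
$$
\mathcal N\,|F_k|^{12}\|\tau_k\|^{12}\|\theta\|=(4/e)^{d_k\chi(X)}\exp\Big(-\frac{2d_k}\pi\mathrm{Vol}_{\rm R}(M)\Big),
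$$
$$
\mathcal N^2\Big(Z_X(k)\,C_k^{\chi(X)}(2\pi)^{(1-k)|P|}\Big)^{12}=(4/e)^{2d_k\chi(X)} .
$$
Eliminating $\mathcal N$ proves the theorem. $\square$

6.2. *Rationality of Ruelle zeta values.* Assume that every component of $\overline X$ and every point of $P$ is defined over a subfield $K$ of $\mathbb C$. Write the exterior product of a $K$-basis of the cusp forms of weight $2k$ as $\Omega_k\tau_k$. Thus $\Omega_k$ is the determinant of the periods $\frac1{2\pi i}\int_X\varphi\wedge\mathrm{ev}(\xi)$, where $\xi$ runs over a basis of Eichler cohomology of torsion one. Write $\sigma=c(\Gamma)\,\sigma_K$, where $\sigma_K$ is a $K$-rational generator of $\kappa$.

**Theorem 6.2.** *For every integer $k\ge2$,*
$$
\prod_{\{\gamma\}}(1-q_\gamma^k)^{-1}\in\frac{\Omega_{k+1}}{\Omega_k}\,c(\Gamma)^k\,K^\times,\qquad
|c(\Gamma)|=\frac{(4/e)^{\chi(X)}}{\|\sigma_K\|}\exp\Big(-\frac2\pi\mathrm{Vol}_{\rm R}(M)\Big).
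$$

*Proof.* The product equals $F_{k+1}/F_k$, and $\mu_k$ is defined over $K$. So the assertions follow from (2) and (3) of Theorem 2.1. $\square$

If $\Gamma\subset PSL_2(\mathbb R)$, the product is the value at $k$ of the Ruelle zeta function. The theorem thus applies to hyperbolic surfaces with funnels, with cusps, or with both.

6.3. *The Apollonian group.* Take four mutually tangent circles bounding disjoint discs. Let $\Gamma_A$ be the orientation-preserving subgroup of the group generated by the reflections in them. Its limit set is the Apollonian gasket, and it has no quasiconformal deformations. Put $Y=\mathbb P^1-\{0,1,\infty\}$.

**Theorem 6.3.** *With $G$ denoting Catalan's constant,*
$$
\frac{F_2(\Gamma_A)}{Z_Y(2)^2}=32\exp\Big(\frac\pi2-\frac{52\,G}{3\pi}\Big)=0.98295\ldots
$$

*Proof.* The four mirrors contain alternate faces of a regular ideal octahedron, whose volume is $4G$. The convex core of $M$ is the double of the octahedron along these faces. Its boundary is totally geodesic and consists of four copies of $Y$. So $\chi(X)=-4$ and $|P|=12$, and the Fuchsian computation in 6.1 gives $\mathrm{Vol}_{\rm R}(M)=8G$.

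There are six cusps, all of rank one. The vertex link of the octahedron is a square, so in each cusp coordinate the limit set spans a strip of width $1/2$. Hence $\|d\zeta_c^+\otimes d\zeta_c^-\|=e^{-\pi}$ and $\|\theta\|=e^{-6\pi}$.

There are no cusp forms of weight $4$ on $Y$, so $\tau_2$ is a number. To compute it, identify $V$ with $\mathfrak{sl}_2$, so that $b(x,y)=-2\operatorname{tr}xy$. The group $\Gamma_A$ is free on the three parabolic elements $1+n_j$, where
$$
n_1=\begin{pmatrix}0&2\\0&0\end{pmatrix},\qquad n_2=\begin{pmatrix}0&0\\2&0\end{pmatrix},\qquad n_3=\begin{pmatrix}2i&2\\2&-2i\end{pmatrix}.
$$
The other three cusps belong to the elements $(1-n_j)(1+n_l)$ with $j<l$.

The identity (6.2) holds for any group with only rank one cusps. It shows that $(2\pi i)^6\tau_2$ is the torsion of a complex $V\to V^3\to\mathbb C^6$. The second map sends a cocycle to twice the first variations of the six cusp traces. By (6.1), eliminating the first three cusps leaves the complex
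$$
V\to\bigoplus_{j=1}^3V/\mathbb Cn_j\to\mathbb C^3,\qquad(x_j)\mapsto\Big(2\operatorname{tr}\big((x_j-x_l)[n_j,n_l]\big)\Big)_{j<l}.
$$

We have $|2\operatorname{tr}(n_3[n_1,n_2])|=32$. After this factor is removed, the complex becomes an exact sequence $\mathbb Z^3\to\mathbb Z^6\to\mathbb Z^3$ in the basis $n_1,n_2,n_3$. This basis has determinant of modulus $16$ with respect to $1,z,z^2$. Hence
$$
(2\pi)^6|\tau_2|=16^2/32^3=2^{-7}.
$$

Theorem 6.1 now gives $Z_Y(2)^4=2^{-10}\exp(104G/3\pi-\pi)\,|F_2|^2$. Conjugation by a reflection replaces each multiplier by its complex conjugate, so $F_2>0$, and the formula follows. $\square$
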